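\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm}
\usepackage[numbers]{natbib}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{remarks}[thm]{Remarks}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathbb A}
\newcommand{\E}{\mathbb E}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\tn}[1]{\lVert #1\rVert_{\mathcal T}}
\newcommand{\av}[1]{\langle #1\rangle_T}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
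\DeclareMathOperator{\Cov}{Cov}

\title{Almost sure small scale creation\\ for the 2D Euler equations via local measurements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The long time behaviour of the Euler equations on the two-dimensional torus is studied for vorticities of regularity $s\in(0,1)$. The flow map is probed by kernels of small spatial resolution, on whose support its derivative is frozen. For Gaussian initial data of any size we show that the vorticity is almost surely unbounded in time in Besov norms of order $s$, with a logarithmic lower bound for time averages. The underlying deterministic inequality also gives unbounded H\"older norms on a dense $G_\delta$ subset of every space $C^s$. This proves Yudovich's conjecture on the generic loss of regularity in the H\"older range, in the sense of both measure and category, and without closeness to a steady state. Moreover, the laws of the random solution at different times are mutually singular.
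\end{abstract}

\section{Introduction}

The two-dimensional Euler equations have been known to be globally well posed since \citet{Wol}, but what a typical solution does for large times is largely unknown. \citet{Yud} conjectured that it creates smaller and smaller scales, so that its regularity deteriorates without bound, see also \citet{MSY} and the survey by \citet{DE}. We prove this for H\"older continuous vorticities, giving two meanings to the word typical. First, the initial vorticity is drawn from a Gaussian measure and growth is shown with probability one. Second, growth is shown on a dense $G_\delta$ subset of each H\"older space $C^s$, $0<s<1$. Both statements come from one inequality for individual solutions.

To be specific, we study on the torus $\T^2$ the equations
\[
\partial_t\omega+u\cdot\nabla\omega=0,\qquad \curl u=\omega,\qquad \dv u=0,
\]
in which the vorticity $\omega$ is carried along by the flow map $X_t$ of the velocity $u$. Let $\omega_0$ be a Gaussian field of regularity $s\in(0,1)$, for instance a periodic Mat\'ern field added to any smooth vorticity. Then $\omega(t)$ belongs at all times to the Besov spaces $B^s_{p,\infty}$, $p<\infty$. Theorem \ref{thm:as} states that almost surely, for all sufficiently large integers $p$,
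\[
\liminf_{T\to\infty}\frac1{T\log T}\int_0^T\norm{\omega(t)}_{B^s_{p,\infty}}^p\,dt>0 .
\]
Behind this is Theorem \ref{thm:flow}, which bounds the time average of an $L^q$-norm of $DX_t$ from below by an explicit measure of the roughness of $\omega_0$. It requires no symmetry, no boundary and no stable background flow. Theorem \ref{thm:baire} is the statement in the sense of Baire.

The restriction $s<1$ is essential for our proofs. In particular, the growth of the vorticity gradient for smooth data, in terms of which Yudovich phrased his conjecture, is not decided here. Neither do we obtain growth in norms of order less than $s$.

The method comes from statistics. \citet{AR} estimate the diffusivity of a stochastic heat equation by testing the solution against a kernel of width $\delta$. After rescaling, the unknown coefficient is frozen at the centre of the kernel. Averages in the resulting constant coefficient model identify it as $\delta\to0$, whatever the lower order terms, and different coefficients give singular laws. In Lagrangian coordinates the Euler equations are a first order elliptic system with the unknown coefficient $DX_t$, and we apply this idea twice. A local measurement of the flow map shows that $\omega_0$ twists the fluid at scale $\delta$ with a speed of order $\delta^s$ for as long as the coefficient can be frozen at that scale. A local measurement of $\omega(t)$ then reads off the size of $DX_t$. In contrast to \cite{AR}, the coefficient has no modulus of continuity that is uniform in time. We use instead that a map with bounded derivative can be far from affine on only boundedly many scales, as in the work of \citet{Dor}. By time $T$ the twisting has reached about $\log T$ scales, and so $DX_t$ must be large.

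Let us relate this to what is known. Solutions with growing norms were constructed by \citet{Nad}, \citet{Den}, \citet{KS} and \citet{Zla}, among others, using boundaries, symmetries or stability. \citet{Koch} showed how stretching by the flow map causes instability in H\"older norms, and we use his perturbation argument for Theorem \ref{thm:baire}. \citet{DEJ} proved generic growth near a large class of stable steady states. Far from equilibrium, \citet{Shn} found a Lyapunov function for solutions of finite smoothness. It rests on the ellipticity of the Biot--Savart law in Lagrangian coordinates, which is also the source of our twisting. \citet{Said} deduced that a norm of the flow map, adapted to the regularity of the data and involving more than one derivative, grows at least like $t^{1/3}$. The closest result is that of \citet{AS}, who obtain loss of regularity in infinite time for a dense $G_\delta$ set of data in a smooth setting. Such a set may have measure zero, and growth of a higher norm does not force growth in $C^s$. To our knowledge, neither an almost sure result nor a generic result on all of $C^s$ was available.

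For many dispersive equations Gaussian measures are quasi-invariant, see \citet{Tzv}. For the Euler equations, \citet{BL} showed that generic Gaussian measures on smoother vorticities are not invariant. In the H\"older range we find that the transported measures are even pairwise singular (Corollary \ref{cor:sing}).

The equations and the local measurements are set up in Section \ref{sec:model}, and Section \ref{sec:scaling} treats the rescaled flow. Two local statistics are constructed in Section \ref{sec:stat}. Section \ref{sec:main} contains the theorems with their proofs, and Section \ref{sec:ex} an explicit example. The supporting estimates are proved in the Appendix.

\section{The model}\label{sec:model}

\subsection{Notation}

Functions on $\T^2=\R^2/\Z^2$ are identified with periodic functions on $\R^2$, and $\norm{\cdot}_p$ is the norm of $L^p(\T^2)$. For matrices $|\cdot|$ is the operator norm, so that $|F^{-1}|=|F|\ge1$ if $\det F=1$. The adjugate of $F$ is $\adj F$. We write $(Df)_{kl}=\partial_lf^k$, $y\wedge y'=y_1y_2'-y_2y_1'$, $y^\perp=(-y_2,y_1)$, $\curl v=\partial_1v^2-\partial_2v^1$ and $\{f,g\}=\nabla f\wedge\nabla g$. The Fourier transform is $\hat\varphi(\xi)=\int\varphi(z)e^{-2\pi i\xi\cdot z}dz$, and $\lambda(D)$ is the Fourier multiplier with symbol $\lambda$. For $0<s<1$ and $1\le p\le\infty$ put
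\[
[f]_{s,p}=\sup_{h\in\R^2\setminus\{0\}}|h|^{-s}\norm{f(\cdot+h)-f}_p .
\]
On functions with mean zero this is a norm of $B^s_{p,\infty}$. Let $C^s$ be the Banach space of continuous functions with mean zero and $[f]_{s,\infty}<\infty$, let $c^s$ be the closure of its smooth elements, and set $\mathcal H=\bigcup_{0<\alpha<1}C^\alpha$. Constants implied by $\lesssim$ depend only on $s$, on integrability exponents and on the kernels fixed below, unless we say otherwise.

\subsection{The Euler equations}

We consider
\begin{equation}\label{eq:euler}
\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=\nabla^\perp\Delta^{-1}\omega,\qquad\omega(0)=\omega_0\in\mathcal H,
\end{equation}
and rely on the following classical facts, see \citet{Wol} and \citet[Chapter 4]{MB}. For $\omega_0\in C^\alpha$ there is a unique solution $\omega(t)=S_t\omega_0$, $t\in\R$, and $Du$ is continuous in $(t,x)$. The flow map, defined by $\partial_tX_t=u(t,X_t)$ and $X_0=\mathrm{id}$, consists of diffeomorphisms of $\R^2$ such that $X_t-\mathrm{id}$ is periodic and
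\[
\det DX_t=1,\qquad\partial_tDX_t=Du(t,X_t)DX_t,\qquad\omega(t,X_t(a))=\omega_0(a).
\]
On bounded time intervals, the $C^\alpha$-norms of $\omega(t)$ and $DX_t$ are bounded in terms of $[\omega_0]_{\alpha,\infty}$. By the Arzel\`a--Ascoli theorem and uniqueness this implies a stability property: if $\tilde\omega_0\to\omega_0$ uniformly, with $[\tilde\omega_0]_{\alpha,\infty}$ bounded, then for every $t$
\begin{equation}\label{eq:stab}
\norm{\tilde\omega(t)-\omega(t)}_\infty+\norm{D\tilde X_t-DX_t}_\infty\to0 .
\end{equation}
In particular, $(S_t)$ is a group of Borel maps on $\mathcal H\subset C(\T^2)$. Note that $\norm{D(X_t^{-1})}_p=\norm{DX_t}_p$. The Calder\'on--Zygmund inequality, applied to increments, gives
\begin{equation}\label{eq:CZ}
[Du(t)]_{s,p}\lesssim[\omega(t)]_{s,p},\qquad1<p<\infty.
\end{equation}

\subsection{Local measurements}

Let $K$ be a smooth radial probability density with support in the unit ball, and let $\rho$ be the probability density on $\R^2$ proportional to $(1+|z|)^{-7}$. Denote by $\mathcal T$ the space of real, even Schwartz functions $\varphi$ with $\hat\varphi$ supported in $\A=\{1/2\le|\xi|\le2\}$, and set $\tn\varphi=\norm{\hat\varphi}_{C^7}$. Fourier inversion shows
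\begin{equation}\label{eq:test}
\int\varphi=0,\qquad|\varphi|+|\nabla\varphi|\lesssim\tn\varphi\,\rho,\qquad\varphi\in\mathcal T.
\end{equation}
Fix a radial $\psi\in\mathcal T$ with $\sum_{n\in\Z}\hat\psi(2^{-n}\xi)=1$ for $\xi\ne0$. The local measurement of a function $f$ at $a\in\T^2$ with resolution $\delta\in(0,1]$ is
\[
P_\delta f(a)=\int_{\R^2}f(a+\delta z)\psi(z)\,dz .
\]
For $f$ with mean zero, $[f]_{s,p}$ is equivalent to $\sup_{n\ge0}2^{ns}\norm{P_{2^{-n}}f}_p$ (\citet[Chapter 3]{ST}).

\section{Scaling properties}\label{sec:scaling}

\subsection{The rescaled flow}

Fix $a$ and $\delta$, which are suppressed in the notation, as is $t$ where possible. For $z\in\R^2$ define
\[
Y_t(z)=\frac{X_t(a+\delta z)-X_t(a)}\delta,\qquad\eta(z)=\omega_0(a+\delta z)-\omega_0(a).
\]
The velocity of $Y_t$ is dominated by the linear field with the trace-free matrix $A_t=Du(t,X_t(a))$, which we treat as a nuisance part. Removing it leaves
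\begin{equation}\label{eq:w}
w_t=\partial_tY_t-A_tY_t,\qquad Dw_t=B_t\,DY_t,\qquad B_t(z)=Du(t,X_t(a+\delta z))-A_t .
\end{equation}
The next identities are the Lagrangian form of the equations due to Cauchy, cf.\ \citet{FV}.

\begin{lem}\label{lem:cauchy}
We have $\eta=B_{21}-B_{12}$ and
\[
\{w^1,Y^1\}+\{w^2,Y^2\}=\eta,\qquad\{w^1,Y^2\}-\{w^2,Y^1\}=0 .
\]
\end{lem}

\begin{proof}
$B_{21}-B_{12}$ is the difference of the vorticities at $X_t(a+\delta z)$ and $X_t(a)$, which is $\eta(z)$. Since $\nabla w^k=\sum_lB_{kl}\nabla Y^l$ and $\{Y^1,Y^2\}=1$, the two left hand sides equal $B_{21}-B_{12}$ and $\tr B=0$.
\end{proof}

This is a linear system for $w$ with coefficient $DY_t$. Its right hand side does not depend on time.

\subsection{Freezing the coefficient}

The frozen coefficient and the corresponding remainder are
\[
F_t=\int K\,DY_t\,dz,\qquad r_t(z)=Y_t(z)-\int K\,Y_t-F_tz .
\]
All errors will be expressed through three functions of $(t,a,\delta)$:
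\[
m=\Big(\int|DY|^4\rho\Big)^{1/4},\qquad\beta=\Big(\int|r|^2\rho\Big)^{1/2},\qquad\gamma=\Big(\int|B|^4\rho\Big)^{1/4}.
\]
They measure the stretching, the distance from an affine map and the oscillation of the velocity gradient. Clearly,
\begin{equation}\label{eq:trivial}
m\ge1,\qquad|F|\lesssim m,\qquad\Big(\int|Dw|^2\rho\Big)^{1/2}\le m\gamma .
\end{equation}

\begin{lem}\label{lem:freeze}
Let $v=(\adj F)w$. Then:
\begin{enumerate}
\item $\big|\int\varphi\,(\curl(F^\top w)-\eta)\big|+\big|\int\varphi\dv v\big|\lesssim\tn\varphi\,m\beta\gamma$ for $\varphi\in\mathcal T$.
\item $|\det F-1|\lesssim m\beta$.
\end{enumerate}
\end{lem}

\begin{proof}
For $C^1$-functions $f,g$ with bounded gradients and a Schwartz function $\varphi$ we have
\begin{equation}\label{eq:ibp}
\int\varphi\,\{f,g\}=-\int g\,\{f,\varphi\},
\end{equation}
by partial integration for smooth $f$ and then by approximation. With $\ell(z)=Fz$,
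\[
\{w^1,\ell^1\}+\{w^2,\ell^2\}=\curl(F^\top w),\qquad\{w^1,\ell^2\}-\{w^2,\ell^1\}=\dv v .
\]
Insert $DY=D\ell+Dr$ in Lemma \ref{lem:cauchy}. The integrals in (i) become sums of terms $\pm\int\varphi\{w^k,r^j\}$, which by \eqref{eq:ibp} are bounded by $\int|r||Dw||\nabla\varphi|$. Now use \eqref{eq:test} and \eqref{eq:trivial}. For (ii) integrate $1=\{Y^1,Y^2\}=\det F+\{\ell^1,r^2\}-\{Y^2,r^1\}$ against $K$ and apply \eqref{eq:ibp}.
\end{proof}

The errors involve $r$, but not its derivative. This matters because only $\beta$ is square summable over the scales, as the following result shows. It is proved in Appendix \ref{app:analytic}.

\begin{prop}\label{prop:scales}
For every $t$, with norms taken in the variable $a$:
\begin{enumerate}
\item $\norm{m}_p\le\norm{DX_t}_p$ for $p\ge4$ and all $\delta$.
\item $\sum_{\delta=2^{-n},\,n\ge0}\norm{\beta}_2^2\lesssim\norm{DX_t}_2^2$.
\item $\norm{\gamma}_4\lesssim\delta^s\norm{DX_t}_{16}^{2s}\,[\omega_0]_{s,16}$ for $0<s<1$ and all $\delta$.
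\end{enumerate}
\end{prop}

\subsection{The initial condition}

Our probabilistic results concern the following data.

\begin{assumption}\label{ass:gauss}
For some $0<s<s'<1$ and a deterministic $\omega_*\in C^{s'}$,
\[
\omega_0(a)=\omega_*(a)+\sum_{k\in\Z^2\setminus\{0\}}\sigma_kg_ke^{2\pi ik\cdot a}.
\]
Here the $g_k$ are standard complex Gaussian variables, independent except for $g_{-k}=\bar g_k$, and the numbers $\sigma_k=\sigma_{-k}\ge0$ satisfy $|k|^{1+s}\sigma_k\to\sigma\in(0,\infty)$ as $|k|\to\infty$.
\end{assumption}

The periodic Mat\'ern field has $\sigma_k=\sigma(\kappa^2+|k|^2)^{-(1+s)/2}$. The amplitude $\sigma$ may be arbitrarily small or large. Randomness enters only through the next lemma, which is proved in Appendix \ref{app:gauss}.

\begin{lem}\label{lem:gauss}
Grant Assumption \ref{ass:gauss}. There are constants $c_p>0$ and a Borel set $\Omega_0\subset\mathcal H$ of probability one such that for $\omega_0\in\Omega_0$, $p\in\N$ and $\delta=2^{-n}\to0$:
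\begin{enumerate}
\item $\delta^{-s}\norm{P_\delta\omega_0}_p$ has a limit in $(0,\infty)$. In particular, $[\omega_0]_{s,p}<\infty$.
\item For all continuous $f$ on $\T^2\times\R^2$ with compact support,
\[
\delta^{-sp}\iint f(a,z)\,|\omega_0(a+\delta z)-\omega_0(a)|^p\,dz\,da\to c_p\iint f(a,z)\,|z|^{sp}\,dz\,da .
\]
\end{enumerate}
\end{lem}

\section{The two local statistics}\label{sec:stat}

\subsection{Motivation and construction}

\paragraph*{Local twist.}
For short times, $Y_t(z)=z+\zeta_t(z)$ with a small displacement $\zeta_t$, and $\int\varphi\curl\zeta_t$ grows like $t\int\varphi\eta$. The speed is only of order $\delta^s$, while the nuisance part $A_t$ acts with a speed of order one. To follow the twisting for a long time we therefore need a version of $\int\varphi\curl\zeta_t$ that is exactly invariant under area preserving linear maps. Areas have this invariance, which suggests
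\[
\Lambda_t(\varphi)=\sum_{i=1}^2\Big(\int K\,\partial_iY_t\Big)\wedge\Big(\int\varphi\,\partial_iY_t\Big),\qquad\varphi\in\mathcal T.
\]

\paragraph*{Local variation.}
A field that is rough in all directions records a deformation in the size of its small increments. For a function $f$ on $\T^2$ we thus consider
\begin{equation}\label{eq:V}
V_{\delta,p}(f)=\delta^{-sp}\iint|f(x+\delta z)-f(x)|^pK(z)\,dz\,dx\le[f]_{s,p}^p .
\end{equation}
For $p=2$, statistics of this kind were used by \citet{GP} and \citet{AC} to recover a fixed deformation of a Gaussian field.

\subsection{Basic error decomposition}

By \eqref{eq:w}, $\partial_t\partial_iY=A\,\partial_iY+\partial_iw$. Because $Ay\wedge y'+y\wedge Ay'=(\tr A)\,y\wedge y'=0$, the nuisance part cancels in the time derivative of $\Lambda$. Using also $Fe_i\wedge y=e_i\wedge(\adj F)y$, we obtain with $v=(\adj F)w$
\begin{equation}\label{eq:decomp}
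\frac d{dt}\Lambda_t(\varphi)=\int\varphi\curl v+\sum_{i=1}^2\Big(\int K\,\partial_iw\Big)\wedge\Big(\int\varphi\,\partial_iY\Big).
\end{equation}
The sum vanishes if $Y$ is affine. The first term is determined, up to small errors, by the constant coefficient system of Lemma \ref{lem:freeze}. Solving that system gives the following result, proved in Appendix \ref{app:main}.

\begin{prop}\label{prop:decomp}
There are smooth even functions $\lambda_t$ on $\A$, measurable in $t$, with
\[
\min_\A\lambda_t\gtrsim m_t^{-2},\qquad\norm{\lambda_t}_{C^7(\A)}\lesssim m_t^{32},
\]
such that for all $\varphi\in\mathcal T$
\[
|\Lambda_t(\varphi)|\lesssim\tn\varphi\,m_t^2,\qquad\Big|\frac d{dt}\Lambda_t(\varphi)-\int\eta\,\lambda_t(D)\varphi\Big|\lesssim\tn\varphi\,m_t^{33}\beta_t\gamma_t .
\]
\end{prop}

We know nothing about the dependence of $\lambda_t$ on time. Being positive, however, these symbols cannot cancel in a time average. The averaged symbol can be inverted, and this determines the kernel $\varphi$ that we shall use.

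\section{Main results}\label{sec:main}

\subsection{Results for the flow map}

Write $\av f=T^{-1}\int_0^Tf(t)\,dt$. The time averaging just described bounds each local measurement of the initial vorticity, see Appendix \ref{app:main} for the proof.

\begin{prop}\label{prop:point}
For $\omega_0\in\mathcal H$, $a\in\T^2$, $\delta\in(0,1]$ and $T>0$,
\[
|P_\delta\omega_0(a)|\lesssim\av{m^{240}}\Big(T^{-1}\av{m^2}+\av{m^{33}\beta\gamma}\Big).
\]
\end{prop}

Summing over locations and scales leads to our basic inequality. From now on $q=1100$. We have made no attempt to lower this exponent.

\begin{thm}\label{thm:flow}
Let $0<s<1$. There is $c>0$ such that for all $\omega_0\in\mathcal H$ with $[\omega_0]_{s,16}<\infty$ and all $T\ge1$
\[
\frac1T\int_0^T\norm{DX_t}_q^q\,dt\ge\frac c{1+[\omega_0]_{s,16}^2}\sum_{n\ge0:\ 2^{ns}\le T}4^{ns}\norm{P_{2^{-n}}\omega_0}_1^2 .
\]
\end{thm}

\begin{proof}
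Denote the left hand side by $M^q$, so that $M\ge1$. Let $\norm\cdot_{(p)}$ be the $L^p$-norm for the uniform distribution of $(t,a)$ on $[0,T]\times\T^2$. Proposition \ref{prop:scales} and Jensen's inequality give
\[
\norm m_{(q)}\le M,\qquad\sum_{\delta=2^{-n}}\norm\beta_{(2)}^2\lesssim M^2,\qquad\norm\gamma_{(4)}\lesssim\delta^sM^2[\omega_0]_{s,16},
\]
as well as $\norm{\av{m^j}}_{q/j}\le M^j$ for $1\le j\le q$. Integrate the bound of Proposition \ref{prop:point} over $a$. Since $\frac{240}q+\frac{33}q+\frac12+\frac14\le1$, H\"older's inequality yields
\[
\delta^{-s}\norm{P_\delta\omega_0}_1\lesssim\delta^{-s}T^{-1}M^{242}+M^{275}[\omega_0]_{s,16}\norm\beta_{(2)} .
\]
Square this and sum over $\delta=2^{-n}$ with $2^{ns}\le T$. The numbers $4^{ns}T^{-2}$ have a bounded sum. Hence the total is $\lesssim M^{484}+M^{552}[\omega_0]_{s,16}^2\le M^q(1+[\omega_0]_{s,16}^2)$.
\end{proof}

\begin{remarks}\mbox{}
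\begin{enumerate}
\item The theorem can be read as a regularity statement. If $\omega_0\in C^s$ and $\norm{DX_t}_q$ is bounded for $t\ge0$, then $\omega_0$ lies in the Besov space $B^s_{1,2}$.
\item The condition $s<1$ enters through Proposition \ref{prop:scales}(iii). For smoother data, $\gamma$ is in general still of order $\delta$, whereas the signal $P_\delta\omega_0$ is of smaller order.
\end{enumerate}
\end{remarks}

\subsection{Results for the vorticity}

The local variation recovers the deformation from a single snapshot. As $X_t$ depends on $\omega_0$, we need this for all deformations simultaneously. The proof is in Appendix \ref{app:main}.

\begin{prop}\label{prop:snap}
Let $\omega_0\in\Omega_0$ and $p\in\N$. For every area preserving $C^1$-diffeomorphism $\Phi$ of $\T^2$ and $\delta=2^{-n}\to0$,
\[
V_{\delta,p}(\omega_0\circ\Phi)\to c_p\iint|D\Phi(x)z|^{sp}K(z)\,dz\,dx .
\]
\end{prop}

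We arrive at the almost sure form of Yudovich's conjecture.

\begin{thm}\label{thm:as}
Grant Assumption \ref{ass:gauss}. Almost surely, $[\omega(t)]_{s,p}<\infty$ for all $t\in\R$ and $p<\infty$, while for every integer $p\ge q/s$
\[
\liminf_{T\to\infty}\frac1{T\log T}\int_0^T\norm{DX_t}_q^q\,dt>0,\qquad\liminf_{T\to\infty}\frac1{T\log T}\int_0^T[\omega(t)]_{s,p}^p\,dt>0 .
\]
In particular, $\limsup_{t\to\infty}[\omega(t)]_{s,p}=\infty$ almost surely.
\end{thm}

\begin{proof}
Let $\omega_0\in\Omega_0$. The finiteness follows from $\omega(t)=\omega_0\circ X_t^{-1}$, Lemma \ref{lem:gauss}(i) and Lemma \ref{lem:comp} below. By Lemma \ref{lem:gauss}(i) with $p=1$, the summands in Theorem \ref{thm:flow} tend to a positive limit. There are $\lfloor s^{-1}\log_2T\rfloor+1$ of them, which proves the first lower bound.

For every matrix $F$ there is a unit vector $e$ with $|Fz|\ge|F||e\cdot z|$ for all $z$. As $K$ is radial, $\int|Fz|^{sp}K(z)dz\gtrsim|F|^{sp}$. Thus \eqref{eq:V} and Proposition \ref{prop:snap} with $\Phi=X_t^{-1}$ show for all $t$
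\[
[\omega(t)]_{s,p}^p\gtrsim c_p\norm{DX_t}_{sp}^{sp}\ge c_p\norm{DX_t}_q^q,
\]
where we used $|DX_t|\ge1$ and $sp\ge q$. The second lower bound follows.
\end{proof}

As in the statistical problem of \cite{AR}, exact identification from small scales goes together with singular laws.

\begin{cor}\label{cor:sing}
Grant Assumption \ref{ass:gauss}. The sets $S_t\Omega_0$, $t\in\R$, are pairwise disjoint. Consequently, the laws of $\omega(t)$ and $\omega(t')$ are mutually singular for $t\ne t'$, and the law of $\omega_0$ is singular to every $(S_t)$-invariant probability measure on $\mathcal H$.
\end{cor}

\begin{proof}
If $\det F=1$, then the ellipse $\{|Fz|\le1\}$ has area $\pi$, so $|Fe|^{-2}$ has mean one over unit vectors $e$. By the strict convexity of $y\mapsto y^{-s}$, the mean of $|Fe|^{2s}$ is at least one, with equality only if $F$ is a rotation.

Let $\omega_0\in\Omega_0$ and suppose that also $S_\tau\omega_0\in\Omega_0$ for some $\tau\ne0$. Proposition \ref{prop:snap} gives the limit of $V_{\delta,2}(S_\tau\omega_0)$ in two ways, from $S_\tau\omega_0$ with $\Phi=\mathrm{id}$ and from $\omega_0$ with $\Phi=X_\tau^{-1}$. Comparing them shows that $DX_\tau$ is a rotation at every point. So $X_\tau$ is an isometry of $\R^2$, and $X_\tau=\mathrm{id}+b$ for some $b\in\R^2$ because $X_\tau-\mathrm{id}$ is periodic. Uniqueness and translation invariance of \eqref{eq:euler} give $X_{t+\tau}=X_t+b$ for all $t$. Then $DX_t$ is bounded, in contradiction to the proof of Theorem \ref{thm:as}.

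By the group property the sets $S_t\Omega_0$ are therefore disjoint. They are Borel, $S_t\Omega_0$ carries the law of $\omega(t)$, and an invariant probability measure gives all of them the same mass, which must be zero.
\end{proof}

\subsection{Genericity in H\"older spaces}

Theorem \ref{thm:flow} provides a dense set of data with unbounded stretching. The perturbation argument of \citet{Koch} turns this into generic growth of the vorticity.

\begin{thm}\label{thm:baire}
Let $0<s<1$ and let $\mathcal B$ be $C^s$ or $c^s$. The set of $\omega_0\in\mathcal B$ with $\sup_{t\ge0}[\omega(t)]_{s,\infty}=\infty$ is a dense $G_\delta$ subset of $\mathcal B$.
\end{thm}

\begin{proof}
By \eqref{eq:stab}, the sets $\mathcal F_R=\{\omega_0\in\mathcal B:\sup_{t\ge0}[\omega(t)]_{s,\infty}\le R\}$ are closed. In view of Baire's theorem it suffices to show that they have no interior points.

The $f\in\mathcal B$ with $\sum_n4^{ns}\norm{P_{2^{-n}}f}_1^2<\infty$ form a linear subspace. It is proper, as it does not contain the function $\sum_{j\ge1}j^{-1/2}2^{-js}\cos(2\pi2^ja_1)\in c^s$. If $\mathcal F_R$ has interior points, it therefore contains a ball of some radius $\varepsilon>0$ whose centre $\omega_0$ lies outside this subspace. By Theorem \ref{thm:flow}, the flow map of $\omega_0$ satisfies $\sup_{t\ge0}\norm{DX_t}_\infty=\infty$.

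Fix $t\ge0$, and choose $a$ and a unit vector $e$ with $|DX_t(a)e|=\norm{DX_t}_\infty^{-1}$. Let $\zeta$ be smooth with support in $\{|z|\le1/2\}$, $\zeta(0)=1$ and $\int\zeta=0$. Let $\zeta_\delta$ be the periodisation of $c\varepsilon\delta^s\zeta((\cdot-a)/\delta)$, where $c>0$ depends only on $\zeta$ and is so small that $[\zeta_\delta]_{s,\infty}<\varepsilon$ for $\delta\le1/2$. For one of the two signs, $\tilde\omega_0=\omega_0\pm\zeta_\delta\in\mathcal F_R$ satisfies
\[
|\tilde\omega_0(a+\delta e)-\tilde\omega_0(a)|\ge c\varepsilon\delta^s .
\]
On the other hand, \eqref{eq:stab} gives $|\tilde X_t(a+\delta e)-\tilde X_t(a)|=\delta(|DX_t(a)e|+o(1))$ for $\delta\to0$. Since the vorticity is transported, we conclude that $R\ge c\varepsilon\norm{DX_t}_\infty^s$. As $t$ was arbitrary, this is a contradiction.
\end{proof}

\section{An explicit example}\label{sec:ex}

Let $\omega_*$ be smooth with mean zero and consider
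\[
\omega_0(a)=\omega_*(a)+\sum_{j\ge1}2^{-js}\cos(2\pi2^ja_1).
\]
Then $\omega_0\in C^s$ and $2^{ns}\norm{P_{2^{-n}}\omega_0}_1\to2/\pi$. Theorem \ref{thm:flow} shows that the time average of $\norm{DX_t}_q^q$ over $[0,T]$ grows at least like $\log T$, for every choice of $\omega_*$.

For $\omega_*=0$ everything can be computed. The solution is a steady shear flow with $X_t(a)=(a_1,a_2+tU(a_1))$, where $U'=\omega_0$. The local twist is $\Lambda_t(\varphi)=t\int\varphi\eta$, and $\beta$ is proportional to $t$ and of typical size $t\delta^s$. Freezing at scale $\delta$ thus breaks down at times of order $\delta^{-s}$. Here $DX_t$ grows linearly, much faster than our bound guarantees, but the vorticity does not change at all. This is why Theorem \ref{thm:as} uses roughness in all directions, in the form of Lemma \ref{lem:gauss}(ii).

\appendix

\section{Proofs}

We begin with the propositions that lead directly to the theorems. The estimates on $m$, $\beta$ and $\gamma$ follow in Section \ref{app:analytic}, and the Gaussian limits in Section \ref{app:gauss}.

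\subsection{Proofs for Sections \ref{sec:stat} and \ref{sec:main}}\label{app:main}

\begin{proof}[Proof of Proposition \ref{prop:decomp}]
The bound on $\Lambda_t$ is immediate from \eqref{eq:test} and \eqref{eq:trivial}. Since $\int\varphi=0$, we have $\int\varphi\,\partial_iY=-\int r\,\partial_i\varphi$. The sum in \eqref{eq:decomp} is therefore $\lesssim\tn\varphi m\beta\gamma$, and it remains to treat $\int\varphi\curl v$.

Assume first that $\det F\ge1/2$. The matrix $G=F^\top F/\det F$ is symmetric and positive definite with $\det G=1$ and $1\le|G|\lesssim m^2$, and $F^\top w=Gv$. Define the real, even symbols
\[
\lambda_t(\xi)=\frac{|\xi|^2}{G\xi^\perp\cdot\xi^\perp},\qquad\tilde\lambda_t(\xi)=-\frac{G\xi^\perp\cdot\xi}{G\xi^\perp\cdot\xi^\perp}.
\]
Then $\lambda_t\ge|G|^{-1}\gtrsim m^{-2}$. On $\A$ the denominator is at least $(4|G|)^{-1}$ and has $C^7$-norm $\lesssim|G|$, so its reciprocal has $C^7$-norm $\lesssim|G|^{15}$. Hence
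\begin{equation}\label{eq:symb}
\norm{\lambda_t}_{C^7(\A)}+\norm{\tilde\lambda_t}_{C^7(\A)}\lesssim|G|^{16}\lesssim m^{32}.
\end{equation}
Expanding $G\xi^\perp$ in the orthogonal basis $\xi^\perp,\xi$ shows $\xi^\perp=\lambda_t(\xi)G\xi^\perp+\tilde\lambda_t(\xi)\xi$, that is,
\[
\nabla^\perp\varphi=G\,\nabla^\perp\lambda_t(D)\varphi+\nabla\tilde\lambda_t(D)\varphi .
\]
Take the scalar product with $v$ and integrate by parts to obtain
\[
\int\varphi\curl v=\int(\lambda_t(D)\varphi)\curl(F^\top w)+\int(\tilde\lambda_t(D)\varphi)\dv v .
\]
By \eqref{eq:symb}, both new test functions lie in $\mathcal T$ with norm $\lesssim m^{32}\tn\varphi$. Lemma \ref{lem:freeze}(i) gives the claim in this case.

If $\det F<1/2$, set $\lambda_t=1$. Lemma \ref{lem:freeze}(ii) shows $1\lesssim m\beta$. From $|Dv|\le|F||Dw|$ and $|\eta|\le2|B|$ we then get
\[
\Big|\int\varphi\curl v\Big|+\Big|\int\varphi\eta\Big|\lesssim\tn\varphi\,m^2\gamma\lesssim\tn\varphi\,m^3\beta\gamma .
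\]
Measurability of $\lambda_t$ follows from the continuity of $t\mapsto F_t$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:point}]
The probability density $\chi(t)=6T^{-3}t(T-t)$ on $[0,T]$ vanishes at both endpoints and satisfies $\chi\lesssim T^{-1}$, $|\chi'|\lesssim T^{-2}$. Put $\bar\lambda=\int_0^T\chi(t)\lambda_t\,dt$. Proposition \ref{prop:decomp} and Jensen's inequality give
\[
\norm{\bar\lambda}_{C^7(\A)}\lesssim\av{m^{32}},\qquad\min_\A\bar\lambda\gtrsim\int_0^T\chi(t)\,m_t^{-2}\,dt\gtrsim\av{m^2}^{-1}.
\]
Define $\varphi\in\mathcal T$ by $\hat\varphi=\hat\psi/\bar\lambda$. This kernel depends on the solution and on $a,\delta,T$, but not on $t$. By the chain rule, $m\ge1$ and Jensen's inequality,
\[
\tn\varphi\lesssim\av{m^{32}}^7\av{m^2}^8\le\av{m^{240}} .
\]
By construction and because $\int\psi=0$,
\[
\int_0^T\chi(t)\int\eta\,\lambda_t(D)\varphi\,dz\,dt=\int\eta\psi=P_\delta\omega_0(a).
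\]
Now integrate the last estimate of Proposition \ref{prop:decomp} against $\chi$:
\[
|P_\delta\omega_0(a)|\lesssim\Big|\int_0^T\chi'(t)\Lambda_t(\varphi)\,dt\Big|+\tn\varphi\av{m^{33}\beta\gamma}.
\]
The first term is $\lesssim T^{-1}\tn\varphi\av{m^2}$, and the result follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:snap}]
Lift $\Phi$ to $\R^2$ and let $\Psi=\Phi^{-1}$. The substitution $a=\Phi(x)$, $a+\delta z'=\Phi(x+\delta z)$ is a measure preserving bijection of $\T^2\times\R^2$. It gives
\[
V_{\delta,p}(\omega_0\circ\Phi)=\delta^{-sp}\iint K\Big(\frac{\Psi(a+\delta z')-\Psi(a)}\delta\Big)|\omega_0(a+\delta z')-\omega_0(a)|^p\,dz'\,da .
\]
The first factor of the integrand vanishes for $|z'|>\norm{D\Phi}_\infty$ and converges uniformly to $K(D\Psi(a)z')$. By Lemma \ref{lem:gauss}(ii), the measures against which it is integrated converge vaguely and have bounded mass on compact sets. So the limit is $c_p\iint K(D\Psi(a)z')|z'|^{sp}dz'da$. Substitute $z'=D\Phi(x)z$ and $a=\Phi(x)$ to conclude.
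\end{proof}

\subsection{Analytical results}\label{app:analytic}

\begin{lem}\label{lem:comp}
Let $\Phi$ be an area preserving $C^1$-diffeomorphism of $\T^2$, $0<s<1$ and $1\le p<\infty$. Then $[f\circ\Phi]_{s,p}\lesssim\norm{D\Phi}_{2p}^s[f]_{s,2p}$.
\end{lem}

\begin{proof}
The mollification $f_\varepsilon=\int f(\cdot+\varepsilon z)K(z)dz$ satisfies $\norm{f-f_\varepsilon}_{2p}\le\varepsilon^s[f]_{s,2p}$ and $\norm{\nabla f_\varepsilon}_{2p}\lesssim\varepsilon^{s-1}[f]_{s,2p}$. As $\Phi$ preserves $L^p$-norms, the chain rule and H\"older's inequality yield
\[
\norm{f\circ\Phi(\cdot+h)-f\circ\Phi}_p\le2\norm{f-f_\varepsilon}_p+|h|\,\norm{\nabla f_\varepsilon}_{2p}\norm{D\Phi}_{2p}.
\]
Choose $\varepsilon=|h|\norm{D\Phi}_{2p}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:scales}]
(i). Jensen's inequality gives $m^p\le\int|DX_t(a+\delta z)|^p\rho(z)dz$. Integrate over $a$.

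(ii). The remainder $r$ is linear in $X_t$ and vanishes for affine maps. If $b_k$ are the Fourier coefficients of $X_t-\mathrm{id}$, we therefore have
\[
r(z)=\delta^{-1}\sum_{k\in\Z^2}b_ke^{2\pi ik\cdot a}H(\delta k,z),\qquad H(\xi,z)=e^{2\pi i\xi\cdot z}-\hat K(\xi)(1+2\pi i\xi\cdot z).
\]
Since $K$ is even and smooth, $\hat K(\xi)=1+O(|\xi|^2)$ and $(1+|\xi|)\hat K(\xi)$ is bounded. This shows $|H(\xi,z)|\lesssim\min(1,|\xi|^2)(1+|z|)^2$. With Parseval's identity in $a$ and $\int(1+|z|)^4\rho<\infty$ we find
\[
\norm\beta_2^2\lesssim\sum_{k\ne0}|k|^2|b_k|^2\min\big(|\delta k|^2,|\delta k|^{-2}\big).
\]
The sum of the last factor over $\delta=2^{-n}$ is bounded uniformly in $k$, and $\sum_k|k|^2|b_k|^2\lesssim\norm{DX_t}_2^2$.

(iii). For $f=Du(t)\circ X_t$ we have
\[
\norm\gamma_4^4=\int\norm{f(\cdot+\delta z)-f}_4^4\,\rho(z)\,dz\lesssim\delta^{4s}[f]_{s,4}^4 .
\]
Lemma \ref{lem:comp} with $\Phi=X_t$, then \eqref{eq:CZ}, and Lemma \ref{lem:comp} with $\Phi=X_t^{-1}$ give
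\[
[f]_{s,4}\lesssim\norm{DX_t}_8^s[Du(t)]_{s,8}\lesssim\norm{DX_t}_8^s[\omega(t)]_{s,8}\lesssim\norm{DX_t}_{16}^{2s}[\omega_0]_{s,16}.\qedhere
\]
\end{proof}

\subsection{Asymptotics for the Gaussian field}\label{app:gauss}

\begin{proof}[Proof of Lemma \ref{lem:gauss}]
Constants may now also depend on the law of $\omega_0$. For bounded $z$, the mean $\omega_*$ contributes $O(\delta^{s'-s})$, uniformly, to $\delta^{-s}P_\delta\omega_0$ and to $\delta^{-s}(\omega_0(\cdot+\delta z)-\omega_0)$. By Minkowski's inequality this does not affect the limits, so let $\omega_*=0$.

Both expressions then have the form $Z_\delta=\delta^{-s}h(\delta D)\omega_0$, where $h=\hat\psi$ or $h(\xi)=e^{2\pi i\xi\cdot z}-1$. In either case $|h(\xi)|\lesssim\min(1,|\xi|)$, locally uniformly in $z$. The field $Z_\delta$ is real, centred, stationary and Gaussian. Its covariance function $C_\delta$ has the Fourier coefficients
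\[
\pi_k=\delta^{-2s}|h(\delta k)|^2\sigma_k^2\lesssim\delta^{2-2s}.
\]
Viewing $\sum_k\pi_k$ as a Riemann sum, dominated by the integrable function $\min(1,|\xi|^2)|\xi|^{-2-2s}$, we see that $C_\delta(0)\lesssim1$ and
\begin{equation}\label{eq:var}
C_\delta(0)\to\sigma^2\int_{\R^2}|h(\xi)|^2|\xi|^{-2-2s}\,d\xi .
\end{equation}
For $h=\hat\psi$ the limit is positive. For increments it is a positive multiple of $|z|^{2s}$, by rotation invariance and scaling.

An expansion in Hermite polynomials shows $|\Cov(g(N),g(N'))|\le|\Cov(N,N')|\Var g(N)$ for jointly Gaussian standard normal $N,N'$. For $p\ge1$ this implies
\[
|\Cov(|Z_\delta(a)|^p,|Z_\delta(b)|^p)|\lesssim C_\delta(0)^{p-1}|C_\delta(a-b)|\lesssim|C_\delta(a-b)| .
\]
For bounded $f$ we conclude that
\begin{equation}\label{eq:varbound}
\Var\Big(\int f|Z_\delta|^p\,da\Big)\lesssim\norm f_\infty^2\norm{C_\delta}_2\le\norm f_\infty^2\big(C_\delta(0)\max_k\pi_k\big)^{1/2}\lesssim\norm f_\infty^2\,\delta^{1-s}.
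\end{equation}
This is summable over $\delta=2^{-n}$. Chebyshev's inequality, the Borel--Cantelli lemma and \eqref{eq:var} prove (i) almost surely for every $p\in\N$. By Bernstein's inequality, (i) implies $\norm{P_\delta\omega_0}_\infty=O(\delta^{s-2/p})$, so that $\omega_0\in\mathcal H$.

For (ii) fix $f$ and integrate over $z$. The expectations converge to the stated limit by \eqref{eq:var} and dominated convergence, since $\E|Z_\delta(a)|^p=C_\delta(0)^{p/2}\E|N|^p$. By Minkowski's inequality the variances still obey the bound \eqref{eq:varbound}, with a constant depending on the support of $f$. Thus (ii) holds almost surely for each $f$. Convergence for a suitable countable family of test functions implies vague convergence, and hence (ii) for all $f$ at once. Let $\Omega_0$ be the set of elements of $\mathcal H$ for which these countably many convergences hold.
\end{proof}

\end{document}
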